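\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\Gal}{\textup{Gal}}

\begin{document}

\title[Number fields without small prime ideals]{Number fields without small prime ideals, and large Euler-Kronecker constants}
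\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under the Generalized Riemann Hypothesis, every number field $K\neq\Q$ has a prime ideal of norm $O((\log|d_K|)^2)$. Probabilistic models suggest that the true exponent is $1$. We prove unconditionally that it is not: in infinitely many number fields, every prime ideal has norm larger than $(\log |d_K|)^{1+1/300}$. With another exponent greater than $1$, the fields can be taken Galois over $\Q$. Assuming GRH, we deduce that the conjectured maximal order of the Euler-Kronecker constants of quadratic fields is exceeded by a constant factor when the degree is allowed to grow. The proofs combine ring class fields of CM fields, quaternion extensions and Golod-Shafarevich towers.
\end{abstract}

\maketitle

\section{Introduction}

For a number field $K$, we write $n_K$ for the degree, $d_K$ for the discriminant, $\OO_K$ for the ring of integers and $N\fa$ for the norm of an ideal $\fa$. The \emph{Euler-Kronecker constant} $\gamma_K$, introduced by Ihara \cite{Ih}, is the constant term in the Laurent expansion of $\zeta_K'/\zeta_K$ at $s=1$. In terms of the von Mangoldt function of $K$,
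\begin{equation}\label{GammaDef}
\gamma_K=\lim_{y\to\infty}\Big(\log y-\sum_{N\fa\leq y}\frac{\Lambda(\fa)}{N\fa}\Big).
\end{equation}
Thus $\gamma_K$ is large when $K$ is short of small prime ideals. The most direct measure of such a shortage is
$$\LN(K):=\min\{N\fp:\ \fp \text{ a non-zero prime ideal of } \OO_K\}.$$

The Generalized Riemann Hypothesis (GRH) implies that the prime ideal theorem holds for norms beyond $(\log|d_K|)^{2+\epsilon}$, whatever the degree. It gives Ihara's bound \cite{Ih}
\begin{equation}\label{Ihara}
\gamma_K\leq (2+o(1))\log\log|d_K|,
\end{equation}
as well as the bound of Lagarias and Odlyzko \cite{LaOd} (see also Bach \cite{Ba})
\begin{equation}\label{LO}
\LN(K)\ll(\log|d_K|)^2.
\end{equation}

The number $2$ in these estimates is the one that appears in Littlewood's bounds for $L(1,\chi)$, and a basic question in the subject is whether it should really be $1$. In small degree all the evidence says that it should. Lamzouri \cite{La} showed that the tails of the distribution of $\gamma_{\Q(\sqrt D)}$ agree with those of a random model in a wide range. This led him to conjecture that, for fundamental discriminants $|D|\leq x$,
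\begin{equation}\label{Conj}
|\gamma_{\Q(\sqrt D)}|\leq \log\log x+\log\log\log x+O(1),
\end{equation}
in agreement with the omega results of Mourtada and Murty \cite{MoMu}. The same picture emerges for $L(1,\chi_D)$ from the work of Granville and Soundararajan \cite{GrSo}, recently refined by Dong and Wang \cite{DoWa}, and for residues of Dedekind zeta functions of small degree from the work of Cho and Kim \cite{ChKi}. See \cite{GGLM} for the GRH bounds on these residues in all degrees.

Since \eqref{Ihara} and \eqref{LO} are uniform in the degree, it is natural to ask whether $2$ can be replaced by $1+o(1)$ for all number fields. The standard examples are consistent with this. For an odd prime $\ell$, the field $K=\Q(\zeta_\ell)$ has $\LN(K)=\ell$ and $\log|d_K|=(\ell-2)\log\ell$. Prescribing the behavior of the small primes by the Chinese remainder theorem also leads to the exponent $1$. As far as we know, no larger exponent has been obtained before.

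The closest earlier result is due to Fiori \cite{Fi} (see also Sardari \cite{Sar}). He showed that in Hilbert class fields $K$ of imaginary quadratic fields, the least \emph{completely split} prime is at least $(\log|d_K|)^{2-o(1)}$. These fields, however, have a great excess of small prime ideals: every prime $p$ which is inert in the quadratic field lies below $n_K/2$ primes of norm $p^2$.

Our main result shows that prime ideals of all residue degrees can be absent up to a power of $\log|d_K|$ larger than the first.

\begin{thm}\label{Main}
There are infinitely many number fields $K$ such that
$$\LN(K)>(\log|d_K|)^{1+1/300}.$$
\end{thm}

The fields that we construct for Theorem \ref{Main} need not be normal. An equivariant form of the construction gives the following.

\begin{thm}\label{Galois}
There is a constant $\delta>0$ for which infinitely many solvable Galois extensions $K/\Q$ satisfy $\LN(K)>(\log|d_K|)^{1+\delta}$.
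\end{thm}

Both theorems are unconditional. To pass to $\gamma_K$ one must also control the prime ideals of larger norm in \eqref{GammaDef}, and for this we use GRH. The outcome is that the constant $2$ in \eqref{Ihara} cannot be lowered to $1$. Hence \eqref{Conj} does not extend to all number fields, even to leading order.

\begin{thm}\label{EK}
Assume GRH for Dedekind zeta functions. There is a constant $\delta>0$ for which infinitely many number fields $K$ satisfy
$$\gamma_K>(1+\delta)\log\log|d_K|.$$
\end{thm}

\begin{rem}
Under GRH, the upper limit of $\log\LN(K)/\log\log|d_K|$ therefore lies in $[1+1/300,\,2]$. We do not determine it, and we have not optimized the constant $1/300$. Our fields have unbounded degree, so the conjecture \eqref{Conj} itself is left open.
\end{rem}

We now describe the argument. As in Fiori's work, a ring class field $H$ of a CM field, of degree about $\sqrt X$, has no split primes of norm up to $X$. There remain about $\sqrt X$ inert primes, which give prime ideals of norm at most $X$. Any set of $Z$ primes can be eliminated by multiplying the degree by about $Z$, and this brings us back exactly to the exponent $1$. Adjoining a quadratic extension is of no help if it only halves the number of offending primes. However, $H$ already contains many biquadratic fields coming from genus theory, and we embed these in quaternion extensions. Each such extension at most doubles the degree of $H$. On the other hand it divides the number of offending primes by \emph{four}, because six of the eight elements of the quaternion group have order $4$.

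Over $\Q$ the resulting gain has only the size of a divisor function. It becomes a power of $X$ over totally real fields of large degree and bounded root discriminant that have many small primes. Such fields come from the Golod-Shafarevich theorem, by cutting towers as in Hajir, Maire and Ramakrishna \cite{HMR}. The idea of using them to turn a gain of divisor-function size into a power gain is taken from OpenAI's counterexample to the unit distance conjecture \cite{Op}. We follow Sawin \cite{Saw} in allowing residue degree two in order to obtain an explicit exponent.

Sections 2 and 3 deal with the ring class field and the quaternion extensions respectively. In Section 4 we assemble them and eliminate the primes that remain. Theorems \ref{Main}, \ref{Galois} and \ref{EK} are then proved in Sections 5, 6 and 7.

\section{A ring class field with no small split primes}

Throughout, $E$ is a totally real field of degree $k$ with odd discriminant $d_E\leq R^k$. The integer $m$ is a product of $s$ distinct primes congruent to $1$ modulo $4$, none of which divides $d_E$. We suppose that $2\leq R\leq m$, and we put
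$$X:=m^{2k}.$$
Since $m\geq 4^s$, we have
\begin{equation}\label{skbound}
2^{sk}\leq X^{1/4}.
\end{equation}
All implied constants are absolute. We begin with two standard estimates.

\begin{lem}\label{Standard}
Let $K$ be a number field of degree $n$.

\textup{(a)} Every ideal class of $K$ contains an integral ideal of norm at most $|d_K|^{1/2}$, and there are at most $2^n|d_K|$ integral ideals of norm at most $|d_K|^{1/2}$.

\textup{(b)} If every prime which ramifies in $K$ divides the integer $\Delta\geq2$, then $\log|d_K|\ll n\log(2n)\log\Delta$.
\end{lem}

\begin{proof}
The first assertion of (a) follows from Minkowski's bound. The second holds because the number of ideals of norm at most $y$ does not exceed $y^2\zeta_K(2)\leq y^2\zeta(2)^n$. Hensel's bound for the different gives $v_p(d_K)\leq n(1+\log n/\log p)$ for each prime $p$ (see \cite[\S1]{Se}), and (b) follows on summing over $p\mid\Delta$.
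\end{proof}

Let $F=E(i)$. As $d_E$ is odd, we have $\OO_F=\OO_E[i]$ and $|d_F|=4^kd_E^2$. Consider the group of principal fractional ideals $(\alpha)$ of $F$, where $\alpha$ is prime to $m$ and is congruent modulo $m$ to an element of $\OO_E$. Let $H$ be the abelian extension of $F$ attached to this group by class field theory. Then $H/F$ is unramified outside $m$. An integral ideal prime to $m$ has trivial Artin symbol in $H$ if and only if it has a generator of the form $u+mvi$ with $u,v\in\OO_E$. Such a generator has $u\neq0$, and since $E$ is totally real,
\begin{equation}\label{Liouville}
N_{F/\Q}(u+mvi)=\prod_{\sigma:E\to\mathbb{R}}\big(\sigma(u)^2+m^2\sigma(v)^2\big)>X\cdot N_{E/\Q}(v)^2.
\end{equation}

\begin{lem}\label{Hole}
We have $n_H\leq 2k(16R^2m)^k$. Moreover, if $\fQ\nmid 2m$ is a prime of $H$ with $N\fQ\leq X$, then the prime $\fp$ of $E$ below $\fQ$ is inert in $F$ and satisfies $N\fp\leq m^k$.
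\end{lem}

\begin{proof}
By Lemma \ref{Standard}(a), the class number of $F$ is at most $(16R^2)^k$. Since $-1$ is a square modulo $m$, we have $\OO_F/m\cong(\OO_E/m)^2$. Hence $(\OO_E/m)^\times$ has index at most $m^k$ in $(\OO_F/m)^\times$, and so $[H:F]\leq(16R^2m)^k$.

Let $\fP$ be the prime of $F$ below $\fQ$, and let $f$ be the residue degree of $\fQ$ over $\fP$. Then $\fP^f=(u+mvi)$ with $u,v\in\OO_E$, and this ideal has norm $N\fQ\leq X$. By \eqref{Liouville} we must have $v=0$. Thus $\fP$ is fixed by complex conjugation. As $F/E$ is unramified at $\fp$, this means that $\fp$ is inert. Finally, $(N\fp)^2=N\fP\leq X$.
\end{proof}

\section{Quaternion extensions of the genus field}

Let $\cS$ be the set of primes of $E$ dividing $m$. Let $V$ be the finite subgroup of $E^\times/E^{\times2}$ formed by the classes which are totally positive, are squares in $E_\fp$ for every $\fp\mid2$, and have even valuation at every prime outside $\cS$. Taking valuations modulo $2$ defines a linear map
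$$\nu:V\longrightarrow\FF_2^{\cS}.$$
For $a\in V$, the extension $E(\sqrt a)/E$ is unramified at all places outside $\cS$, including the infinite ones. It is tamely ramified, so its conductor divides $m$.

We say that $a$ is a square at $\fp$ if it is a square in $E_\fp$. For disjoint sets $\cA,\cB\subset\cS$, let $V(\cA,\cB)$ be the group of $a\in V$ such that $\nu(a)$ is supported on $\cA$ and $a$ is a square at every prime of $\cB$.

\begin{lem}\label{Supply}
There is an integer $\rho\geq 0$, with $2^\rho\leq(32R)^k$, such that for all disjoint $\cA,\cB\subset\cS$ we have
$$\dim\nu\big(V(\cA,\cB)\big)\geq|\cA|-|\cB|-\rho.$$
\end{lem}

\begin{proof}
Let $C$ be the ray class group of $E$ modulo $8$ and all the infinite places, and write $|C/C^2|=2^\rho$. By Lemma \ref{Standard}(a), $|C|\leq(2R)^k8^k2^k$. The kernel of the natural map $\FF_2^\cA\to C/C^2$ has dimension at least $|\cA|-\rho$. If $(e_\fp)$ lies in this kernel, then $\prod\fp^{e_\fp}=(a)\fc^2$ for some fractional ideal $\fc$ and some totally positive $a\equiv1\pmod 8$. Such an $a$ is a square at every prime above $2$. It therefore belongs to $V(\cA,\emptyset)$, and $\nu(a)=(e_\fp)$. Finally, the elements of $V(\cA,\emptyset)$ have even valuation at each $\fp\in\cB$, so those which are squares at $\fp$ form a subgroup of index at most $2$.
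\end{proof}

\begin{lem}\label{Genus}
For every $a\in V$ we have $\sqrt a\in H$.
\end{lem}

\begin{proof}
Let $\alpha\in F^\times$ be prime to $m$ and congruent to $u\in\OO_E$ modulo $m$. Then $N_{F/E}(\alpha)\equiv u^2\pmod m$, so the ideal $(N_{F/E}(\alpha))$ has trivial Artin symbol in $E(\sqrt a)/E$. It follows that $(\alpha)$ has trivial Artin symbol in $F(\sqrt a)/F$. By the definition of $H$, this gives $F(\sqrt a)\subset H$.
\end{proof}

Next we bound the number of primes which split in many of these quadratic extensions. We can afford to lose a factor which is exponential in $k$, provided that it does not depend on $m$.

\begin{lem}\label{Count}
Let $a_1,\dots,a_r\in V$ have linearly independent images under $\nu$, and put $M=E(\sqrt{a_1},\dots,\sqrt{a_r})$. For $Y\geq m^k$, the number of primes $\fp\nmid m$ of $E$ with $N\fp\leq Y$ which split completely in $M$ is at most $(6R^{3/2})^k\,2^{-r}Y$.
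\end{lem}

\begin{proof}
The Artin symbol of principal ideals defines a homomorphism
$$\psi:(\OO_E/m)^\times\longrightarrow\Gal(M/E)\cong\FF_2^r.$$
If $\psi$ were not surjective, some quadratic subextension of $M/E$ would lie in the Hilbert class field of $E$. This is impossible, because the $\nu(a_j)$ are independent. Hence $|\ker\psi|\leq 2^{-r}m^k$.

Let $\fp$ be one of the primes to be counted, and put $B=Y^{1/k}R^{1/2}$. The lattice $\fp\subset\mathbb{R}^k$ has covolume at most $B^k$. By Minkowski's theorem it contains some $\alpha\neq0$ all of whose conjugates lie in $[-B,B]$. More precisely, applying the theorem to the smallest admissible cube, we may take $|N_{E/\Q}(\alpha)|\leq d_E^{1/2}N\fp$. Thus $(\alpha)=\fp\fc$ with $N\fc\leq d_E^{1/2}$. The pair $(\alpha,\fc)$ determines $\fp$, and by Lemma \ref{Standard}(a) there are at most $(2R)^k$ possibilities for $\fc$.

Fix $\fc$, together with one relation $(\alpha_0)=\fp_0\fc$ of this kind. For any other such relation, the ideal $(\alpha/\alpha_0)=\fp\fp_0^{-1}$ is prime to $m$ and has trivial Artin symbol in $M$. Therefore $\alpha\equiv w\alpha_0\pmod{m\OO_E}$ for some $w\in\ker\psi$, and $\alpha$ is confined to at most $2^{-r}m^k$ residue classes modulo $m$. Two distinct elements of the same class differ by at least $m$ in some real embedding. So each class has at most
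$$(2B/m+1)^k\leq(3R^{1/2})^k\,Y/m^k$$
elements in $[-B,B]^k$. Multiplying the three bounds completes the proof.
\end{proof}

We call a pair $(a,b)\in V^2$ \emph{admissible} if $\nu(a)$ and $\nu(b)$ are non-zero and, at every prime where one of $a,b$ has odd valuation, the other is a square. In this case $\nu(a)$ and $\nu(b)$ have disjoint supports, so $E(\sqrt a,\sqrt b)/E$ is biquadratic. By a quaternion extension we mean a Galois extension whose group is the quaternion group of order $8$.

\begin{lem}\label{Quaternion}
Let $(a,b)$ be admissible, and put $B=E(\sqrt a,\sqrt b)$. Then $B$ is contained in a quaternion extension $Q/E$ which is unramified at all finite primes not dividing $2m\fc$, for some integral ideal $\fc$ with $N\fc\leq d_E^{1/2}$.
\end{lem}

\begin{proof}
Witt's criterion \cite{Wi} states that $B$ lies in a quaternion extension of $E$ if and only if the product of the quaternion algebras $(a,b)$, $(a,-1)$ and $(b,-1)$ is trivial in the Brauer group of $E$. Moreover, if $B(\sqrt\beta)$ is such an extension, then so is $B(\sqrt{c\beta})$ for every $c\in E^\times$.

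All three algebras split at the real and the dyadic places, where $a$ and $b$ are squares. They split at the odd primes outside $\cS$, where all valuations are even. At a prime of $\cS$, the element $-1$ is a square, and either $a$ and $b$ both have even valuation or one of them is a square. So the three algebras split everywhere locally, and hence globally. Let $B(\sqrt\beta)$ be a quaternion extension of $E$.

The conjugates of $\beta$ over $E$ differ from $\beta$ by squares in $B$. Thus the valuations of $\beta$ at the primes above a given prime $\fp$ of $E$ all have the same parity. Let $\fc_0$ be the product of the primes $\fp\nmid2m$ for which they are odd. Choose $c\in E^\times$ such that $\fc=c\fc_0$ is integral of norm at most $d_E^{1/2}$. Since $B/E$ is unramified outside $m$, the element $c\beta$ has even valuation at every prime of $B$ not dividing $2m\fc$. We take $Q=B(\sqrt{c\beta})$.
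\end{proof}

The subgroup $\Gal(Q/B)$ is the center of the quaternion group, and every element outside it has order $4$. This gives the following property of any quaternion extension $Q/E$ containing $B$:
\begin{equation}\label{OrderFour}
\begin{gathered}
\text{a prime of $E$ which is unramified in $Q$ either splits}\\
\text{completely in $B$, or has residue degree $4$ in $Q$.}
\end{gathered}
\end{equation}
We finish this section by showing that admissible pairs are plentiful.

\begin{lem}\label{Pairs}
There are admissible pairs $(a_1,b_1),\dots,(a_J,b_J)$, with
$$2J>|\cS|-11(\rho+1),$$
such that the $2J$ vectors $\nu(a_j),\nu(b_j)$ are linearly independent.
\end{lem}

\begin{proof}
Suppose that we have found $j\geq 0$ pairs, and a set $\cT\subset\cS$ of size $2j$ on which the restrictions of their $2j$ vectors are independent. We show how to add a pair if $|\cS|-2j\geq11(\rho+1)$.

Choose disjoint sets $\cB_1,\cB_2\subset\cS\setminus\cT$ of size $\rho+1$, and put $\cB=\cB_1\cup\cB_2$. Lemma \ref{Supply} gives $b'\in V(\cB_1,\emptyset)$ and $b''\in V(\cB_2,\emptyset)$ with non-zero images under $\nu$. The set $\cS\setminus(\cT\cup\cB)$ has at least $9(\rho+1)$ elements, and at each of them one of $b'$, $b''$, $b'b''$ is a square. Hence one of these three elements, say $b$, is a square at every prime of a set $\cA\subset\cS\setminus(\cT\cup\cB)$ of size $3(\rho+1)$. Note that $\nu(b)\neq0$.

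By Lemma \ref{Supply} again, there exists $a\in V(\cA,\cB)$ with $\nu(a)\neq0$. The pair $(a,b)$ is admissible. The vectors $\nu(a)$ and $\nu(b)$ vanish on $\cT$ and have disjoint supports. Adding to $\cT$ one prime from each support therefore restores the induction hypothesis.
\end{proof}

\section{Eliminating the remaining primes}

Let $(a_j,b_j)$, for $1\leq j\leq J$, be admissible pairs. Let $r$ be the dimension of the span of the vectors $\nu(a_j),\nu(b_j)$, and suppose that $J\leq r$. Then $J\leq r\leq sk\ll\log X$. For each $j$, let $Q_j$ be a quaternion extension of $E$ containing $B_j=E(\sqrt{a_j},\sqrt{b_j})$. We suppose that all the $Q_j/E$ are unramified at the finite primes not dividing $2mD$, where $D\leq X^{5J}$ is a positive integer. Such fields exist by Lemma \ref{Quaternion}. Define
$$K_0:=HQ_1\cdots Q_J,\qquad Z:=(6R^{3/2}m)^k2^{-r},\qquad \Theta:=(96R^{7/2})^k2^{J-r}.$$
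By \eqref{skbound} we have $X^{1/4}\leq Z\leq X^2$. By Lemma \ref{Genus} each $B_j$ lies in $H$, so $[K_0:H]\leq2^J$. Lemma \ref{Hole} now gives
\begin{equation}\label{Degree}
n_{K_0}\leq2k(16R^2m)^k2^J,\qquad\text{and hence}\qquad n_{K_0}Z\leq2k\,\Theta X.
\end{equation}

\begin{pro}\label{FewPrimes}
There is a set $\cP$ of $O(Z)$ rational primes, containing every prime divisor of $2m\,d_ED$, such that every prime ideal of $K_0$ of norm at most $X$ lies above a prime of $\cP$. Moreover $\sum_{p\in\cP}\log p\ll Z\log X$.
\end{pro}

\begin{proof}
We place $p$ in $\cP$ in each of the following cases:
\begin{itemize}
\item[(i)] $p$ divides $2m\,d_ED$;
\item[(ii)] $p\leq X^{1/4}$;
\item[(iii)] $p$ lies below a prime $\fp\nmid m$ of $E$, with $N\fp\leq m^k$, which splits completely in every $B_j$.
\end{itemize}
Since $\log(2m\,d_ED)\ll(\log X)^2$, there are $O(X^{1/4})$ primes of the first two kinds. Applying Lemma \ref{Count} to $r$ of the elements $a_j,b_j$ with independent images, we see that there are at most $Z$ primes of the third kind. Both estimates for $\cP$ follow.

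Now take a prime of $K_0$ of norm at most $X$, and let $\fp$ and $p$ be the primes of $E$ and $\Q$ below it. Suppose that (i) and (ii) fail. Then $N\fp\leq m^k$ by Lemma \ref{Hole}. Furthermore, $\fp$ is unramified in every $Q_j$ and $(N\fp)^4>X$. By \eqref{OrderFour}, $\fp$ splits completely in every $B_j$, so (iii) holds.
\end{proof}

\begin{pro}\label{NoPrimes}
There is a prime $\ell$ such that the field $K=K_0(\zeta_\ell)$ satisfies
$$\LN(K)>X\qquad\text{and}\qquad\log|d_K|\ll\Theta X(\log X)^6.$$
\end{pro}

\begin{proof}
Consider the integer
$$P=\prod_{p\in\cP}\Big(p\prod_{\substack{f\geq1\\ p^f\leq X}}(p^f-1)\Big).$$
We have $\log P\ll Z(\log X)^2$. By Chebyshev's estimate, there is a prime $\ell\ll Z(\log X)^2$ which does not divide $P$.

Suppose that $K$ has a prime ideal of norm $p^f\leq X$. Then $p\in\cP$ by Proposition \ref{FewPrimes}, and in particular $p\neq\ell$. So the residue field contains an element of order $\ell$. Therefore $\ell$ divides $p^f-1$, which divides $P$. This is a contradiction.

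By \eqref{Degree} we have $n_K\leq\ell\, n_{K_0}\ll\Theta X(\log X)^3$, and in particular $\log n_K\ll\log X$. The primes which ramify in $K$ divide $\Delta=2m\,d_ED\ell$, and $\log\Delta\ll(\log X)^2$. The bound for the discriminant follows from Lemma \ref{Standard}(b).
\end{proof}

It remains to find fields $E$ for which $\Theta$ is a negative power of $X$.

\section{Towers with many small primes: proof of Theorem \ref{Main}}

Let $\lambda\in\{2,3\}$, and let $T$ be a set of $t$ primes congruent to $1$ modulo $2\lambda$. Let $G_T$ be the Galois group of the maximal totally real pro-$\lambda$ extension of $\Q$ unramified outside $T$. This extension is tamely ramified.

\begin{lem}\label{Tower}
The quotient of $G_T$ by the closed normal subgroup generated by at most $t^2/4-t-1$ elements of its Frattini subgroup is infinite.
\end{lem}

\begin{proof}
By the Kronecker-Weber theorem, the Frattini quotient of $G_T$ is $(\Z/\lambda\Z)^t$. By Shafarevich's bound for the relation rank, $G_T$ has a presentation as a pro-$\lambda$ group with $t$ generators and at most $t+1$ relations (see \cite[Chapter 11]{Ko}). The quotient in question therefore has generator rank $t$ and relation rank at most $t^2/4$. The Golod-Shafarevich theorem \cite[Chapter 7]{Ko} states that a finite $\lambda$-group of generator rank $t\geq1$ has relation rank greater than $t^2/4$.
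\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We take $\lambda=2$, $t=9000$ and $s=2\cdot10^7$. For $x\geq800$ there are more than $x/(2\log x)$ primes $p\leq x$ with $p\equiv1\pmod4$, by \cite[Corollary 1.6]{BMOR}. So we may choose for $T$ a set of $t$ such primes below $2^{20}$, and for $m$ a product of $s$ further such primes below $2^{30}$.

For each prime of $T$ choose a topological generator of an inertia group in $G_T$, and for each prime dividing $m$ choose a Frobenius element. The squares of these $t+s$ elements lie in the Frattini subgroup, and $t+s\leq t^2/4-t-1$. By Lemma \ref{Tower}, there are totally real Galois fields $E$ of arbitrarily large degree $k$, unramified outside $T$, in which the primes of $T$ have ramification index at most $2$ and the primes dividing $m$ have residue degree at most $2$. For these fields,
$$d_E\leq\prod_{p\in T}p^{k/2}\leq R^k\quad\text{with } R=2^{90000},\qquad\text{and}\qquad|\cS|\geq\frac{sk}2.$$
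As $m\geq 5^s>R$, the assumptions of Section 2 hold.

We apply Proposition \ref{NoPrimes} to the pairs given by Lemma \ref{Pairs}. Here $r=2J$, and
$$2^{J-r}=2^{-J}\ll2^{-sk/4}(32R)^{11k/2}.$$
Since $96\cdot32^{11/2}<2^{35}$, we obtain
$$\Theta\ll\big(2^{35-s/4}R^9\big)^k=2^{-4189965\,k}.$$
On the other hand $X\leq2^{60sk}=2^{1.2\cdot10^9k}$, so $\Theta\ll X^{-1/287}$. For large $k$, the field $K$ of Proposition \ref{NoPrimes} therefore satisfies $\log|d_K|\leq X^{1-1/290}$. Consequently
$$\LN(K)>X\geq(\log|d_K|)^{290/289}>(\log|d_K|)^{1+1/300}.$$
Since $n_K\geq k$, we obtain infinitely many fields in this way.
\end{proof}

\section{Galois fields: proof of Theorem \ref{Galois}}

Passing to the Galois closure of $K_0$ could increase the degree far too much. Instead we choose a family of admissible pairs which is stable under conjugation.

Suppose that $E/\Q$ is Galois with group $\Gamma$ of odd order $k$, and that the primes dividing $m$ split completely in $E$. Then $A=\FF_2[\Gamma]$ is a semisimple algebra, $\FF_2^\cS\cong A^s$ as an $A$-module, and $\nu$ is $\Gamma$-equivariant. Any conjugate of an admissible pair is admissible.

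\begin{lem}\label{Modules}
Let $U$ and $U_0$ be submodules of $A^s$, with $U_0\cong A^w$, and let $0\leq\theta\leq1$. The number of $v\in U_0$ such that $\dim(U+Av)\leq\dim U+\theta k$ is at most $2^{k+\theta wk}\,|U\cap U_0|$.
\end{lem}

\begin{proof}
For such a $v$, the left ideal $I=\{x\in A: xv\in U\}$ has codimension at most $\theta k$. Write $I=Ae$, where $e$ is an idempotent. There are at most $2^k$ choices for $e$. We have $v=ev+(1-e)v$, where $ev\in U\cap U_0$ and $(1-e)v\in(1-e)U_0$. Since $A$ is a product of matrix algebras over fields,
$$\dim(1-e)U_0=w\dim(1-e)A=w\dim A(1-e)\leq\theta wk.$$
The result follows.
\end{proof}

\begin{lem}\label{Orbits}
Let $w=\lceil100\log(64R)/\log 2\rceil$, and suppose that $s\geq100w$. If $U\subset\FF_2^\cS$ is a submodule with $\dim U\leq sk/200$, then there is an admissible pair $(a,b)$ such that
$$\dim\big(U+A\nu(a)+A\nu(b)\big)\geq\dim U+\frac{5k}4.$$
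\end{lem}

\begin{proof}
The choice of $w$ ensures that $k+\rho\leq wk/100$. Form at least $s/(2w)$ disjoint sets, each consisting of $w$ prime divisors of $m$. The primes of $E$ above one of these sets form a set $\cB$ with $\FF_2^\cB\cong A^w$. The corresponding spaces $U\cap\FF_2^\cB$ are in direct sum, so we may fix one set $\cB$ with $\dim(U\cap\FF_2^\cB)\leq wk/100$.

Choose $b$ uniformly at random in $V(\cB,\emptyset)$. By Lemma \ref{Supply}, $\nu(b)$ is uniformly distributed in a subspace of $\FF_2^\cB$ of dimension at least $wk-\rho$. By Lemma \ref{Modules}, the probability that $\dim(U+A\nu(b))\leq\dim U+0.95k$ is at most
$$2^{k+\rho-0.04wk}\leq2^{-0.03wk}<\frac14.$$
At each prime of $\cS\setminus\cB$, the element $b$ is a non-square with probability at most $1/2$. By Markov's inequality, the probability that it is a non-square at more than two thirds of these primes is at most $3/4$. We can therefore fix $b$ so that $U'=U+A\nu(b)$ has dimension greater than $\dim U+0.95k$, and so that $b$ is a square at every prime of a set $\cA\subset\cS\setminus\cB$ with $|\cA|\geq(s-w)k/3\geq0.33sk$.

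By Lemma \ref{Supply}, the space $\nu(V(\cA,\cB))$ has dimension at least
$$0.33sk-wk-\rho\geq0.31sk.$$
By Lemma \ref{Modules}, the number of $v\in A^s$ with $\dim(U'+Av)\leq\dim U'+0.3k$ is at most
$$2^{k+0.3sk}|U'|\leq2^{2k+0.305sk}<2^{0.31sk}.$$
Hence there exists $a\in V(\cA,\cB)$ with $\dim(U'+A\nu(a))>\dim U'+0.3k$. The pair $(a,b)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Galois}]
Take $\lambda=3$, and let $T$ consist of the first $t$ primes congruent to $1$ modulo $6$, where $t$ is a large constant. Put $R=\prod_{p\in T}p$, $s=\lfloor t^2/5\rfloor$ and $g=\lfloor s/400\rfloor$. Then
\begin{equation}\label{Sizes}
\log R\ll t\log t,\qquad\text{while}\qquad s\asymp g\asymp t^2.
\end{equation}
Let $\Phi$ be the field fixed by the Frattini subgroup of $G_T$. By Chebotarev's theorem, we may take for $m$ a product of $s$ primes which split completely in $\Phi(i)$. Their Frobenius elements lie in the Frattini subgroup. Lemma \ref{Tower} now gives Galois fields $E$ of arbitrarily large $3$-power degree $k$, unramified outside $T$, in which these $s$ primes split completely. We have $d_E\leq R^k$, since the ramification is tame. By \eqref{Sizes}, the assumptions of Section 2 and of Lemma \ref{Orbits} hold if $t$ is large.

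Starting from $U=0$, we apply Lemma \ref{Orbits} a total of $g$ times. This is allowed, since each step adds at most $2k$ to the dimension. We list the resulting $g$ pairs together with all their conjugates. This gives $J=gk$ admissible pairs with $r\geq5J/4$, so that
\begin{equation}\label{ThetaGalois}
\Theta\leq\big(96R^{7/2}\,2^{-g/4}\big)^k.
\end{equation}
For each of the $g$ original pairs we choose a quaternion extension by Lemma \ref{Quaternion}, and for the conjugate pairs we take the conjugate extensions. Then $Q_1\cdots Q_J$ is Galois over $\Q$. So is $H$, since the group of ideals defining it is stable under $\Gal(F/\Q)$. The field $K$ of Proposition \ref{NoPrimes} is therefore Galois over $\Q$, and it is solvable by construction.

If $t$ is large enough, then \eqref{Sizes} and \eqref{ThetaGalois} give $\Theta\leq e^{-k}=X^{-1/(2\log m)}$. Since $m$ is fixed, the theorem follows on letting $k\to\infty$.
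\end{proof}

\section{Large Euler-Kronecker constants: proof of Theorem \ref{EK}}

In this section we assume GRH. For every number field $K\neq\Q$ and every $y\geq2$ we then have (see \cite{GrMo})
$$\sum_{N\fa\leq y}\Lambda(\fa)=y+O\big(y^{1/2}\log y\,(\log|d_K|+n_K\log y)\big).$$
Since $n_K\ll\log|d_K|$, partial summation and \eqref{GammaDef} yield
\begin{equation}\label{Mertens}
\sum_{N\fa\leq y}\frac{\Lambda(\fa)}{N\fa}=\log y-\gamma_K+O\Big(\frac{(\log y)^2\log|d_K|}{y^{1/2}}\Big).
\end{equation}
We must make sure that the absence of primes below $X$ is not offset by an excess of primes above $X$. To do so, we introduce an average at each of the three stages of the construction.

\begin{proof}[Proof of Theorem \ref{EK}]
We keep the fields $E$ and the $J=gk$ admissible pairs from the proof of Theorem \ref{Galois}. The constant $t$ will be large, and $k$ will be large in terms of $t$ and $m$. Put $W=(17R^2)^k$. By \eqref{Sizes}, and since $m\geq5^s$, we may suppose that
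\begin{equation}\label{WSize}
W^32^J\leq X^{1/10}.
\end{equation}
For a number field $K$, let $\Sigma(K)$ be the sum of $(\log N\fP)/N\fP$ over the prime ideals $\fP$ of $K$ whose norm is a prime number in $(X,X^3]$.

\medskip
\noindent\emph{Step 1: enlarging the conductor.} Let $\ff$ be a prime of $E$ with $W<N\ff\leq W^2$. For large $k$ it does not divide $2m$. Define $H_\ff$ in the same way as $H$, with the modulus $m\ff$ in place of $m$. Then $H\subset H_\ff$ and $[H_\ff:H]\leq N\ff+1$. We choose $\ff$ at random, with probability proportional to $(\log N\ff)/N\ff$. By \eqref{Mertens} applied to $E$, the sum of these weights is $\log W+O(1)$, the contribution of higher prime powers being negligible.

Let $\fQ$ be a prime of $H$ whose norm is a prime number in $(X,XW^6]$. The prime of $F$ below it has the form $(u+mvi)$ with $v\neq0$. The ideal $(v)$ does not depend on the choice of this generator. Indeed, two choices differ by a unit of the form $u'+mv'i$, and $v'=0$ by \eqref{Liouville}. It follows that a prime of $H_\ff$ above $\fQ$ can have prime norm only if $\ff\mid v$. By \eqref{Liouville}, we have $|N_{E/\Q}(v)|<W^3$, and $\ff\mid v$ forces $N\fQ>XW^2$. The expected number of primes of prime norm above $\fQ$ is therefore zero if $N\fQ\leq XW^2$. Otherwise it is
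$$\ll\frac1{\log W}\sum_{\ff\mid v}\log N\ff\ll1.$$

By Lemmas \ref{Standard}(b) and \ref{Hole}, the error term in \eqref{Mertens} is $O(1)$ for the field $H$ when $y\geq XW^2$, and for the field $H_\ff$ when $y\geq XW^6$. The first fact shows that the norms up to $XW^6$ contribute $O(\log W)$ to $\Sigma(H_\ff)$ on average. The second shows that the larger norms contribute at most $2\log X+O(1)$. Hence we may fix $\ff$ so that
\begin{equation}\label{StepOne}
\Sigma(H_\ff)\leq2\log X+O(\log W).
\end{equation}

\medskip
\noindent\emph{Step 2: twisting the quaternion extensions.} Let $B_j(\sqrt{\beta_j})$ be the extensions provided by Lemma \ref{Quaternion}. Choose integers $c_1,\dots,c_J$ independently and uniformly in $[1,X^4]$, and put $Q_j=B_j(\sqrt{c_j\beta_j})$. These quaternion extensions satisfy the assumptions of Section 4. Let $K_0$ and $\cP$ be as in that section, and put $K_1=K_0H_\ff$.

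Take a prime of $H_\ff$ of prime norm $p\in(X,X^3]$. Each $\beta_j$ has even valuation there. The number of primes of $K_1$ of norm $p$ above it is at most $\prod_j\varepsilon_j$, where $\varepsilon_j=0$ if $p\nmid c_j$ and $c_j\beta_j$ is a local non-square, and $\varepsilon_j=2$ otherwise. The $\varepsilon_j$ are independent, with mean $1+O(1/X)$. Since $J\ll\log X$, we may fix the $c_j$ so that
\begin{equation}\label{StepTwo}
\Sigma(K_1)\leq\Sigma(H_\ff)+O(1).
\end{equation}

\medskip
\noindent\emph{Step 3: eliminating $\cP$.} Put $\Pi=\prod_{p\in\cP}p$ and $l=\lceil5\log X\rceil$, so that $2^l>X^3$. By the Chinese remainder theorem, there is a monic polynomial $\phi\in\Z[x]$ of degree $l$, with coefficients in $[0,\Pi)$, which is irreducible modulo every $p\in\cP$. Choose an integer $c$ uniformly in $[1,X^4]$. Let $\xi$ be a root of $\phi+c\Pi$, and put $K=K_1(\xi)$. Every prime of $K$ above $\cP$ has norm at least $2^l>X^3$. Thus $\LN(K)>X$, by Proposition \ref{FewPrimes}.

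Take a prime of $K_1$ of prime norm $p\in(X,X^3]$, with $p\notin\cP$. If $\phi+c\Pi$ is separable modulo $p$, the number of primes of $K$ of norm $p$ above it is at most the number of roots of $\phi+c\Pi$ in $\FF_p$. The number of roots has mean $1$ as $c$ varies modulo $p$. Separability fails for fewer than $l$ classes of $c$ modulo $p$, and in that case there are at most $l$ primes. So the expected number of primes is at most $1+O(l^2/X)$. By \eqref{StepOne} and \eqref{StepTwo}, we may fix $c$ so that
\begin{equation}\label{StepThree}
\Sigma(K)\leq2\log X+O(\log W).
\end{equation}

We have $n_{K_1}\leq2W^2n_{K_0}$, and $\log|d_{K_1}|\ll n_{K_1}(\log X)^3$ by Lemma \ref{Standard}(b). The logarithm of the absolute discriminant of $\phi+c\Pi$ is $\ll l\log(lX^4\Pi)\ll Z(\log X)^2$. The root discriminant of a compositum is at most the product of the root discriminants. Using \eqref{Degree} and \eqref{ThetaGalois}, we deduce that
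\begin{equation}\label{FinalDisc}
\log|d_K|\ll n_{K_1}Z(\log X)^2\ll W^42^{-gk/4}X(\log X)^3.
\end{equation}
By \eqref{Sizes}, the right hand side is $o(X)$ as $k\to\infty$, if $t$ is large enough.

\medskip
\noindent\emph{Step 4: norms which are not prime.} We claim that the ideals of $K$ of norm $p^f\leq X^3$, with $f\geq2$, contribute $O(1)$ to the sum in \eqref{Mertens}. Only norms with $p^f>X$ and $p\notin\cP$ occur, and each contributes at most $n_K(\log p)/p^f$.

By \eqref{Degree} and \eqref{WSize} we have $n_K\ll X^{3/5}(\log X)^2$. So the terms with $f\geq3$ contribute $\ll n_KX^{-2/3}\ll1$.

If $f=2$, then some prime of $K$ above $p$ has residue degree at most $2$. The prime of $E$ below it has norm $p$, because $E/\Q$ is Galois of odd degree. By \eqref{OrderFour}, it splits completely in every $B_j$. By Lemma \ref{Count}, the number of such $p\leq Y$ is at most $ZY/X^{1/2}$ for $Y\geq X^{1/2}$. These terms therefore contribute $\ll n_KZ(\log X)/X$. This is $O(1)$ by the second inequality in \eqref{FinalDisc}, since $n_K\leq l\,n_{K_1}$. The claim follows.

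\medskip
We now apply \eqref{Mertens} to $K$ with $y=X^3$. Together with \eqref{StepThree}, this gives
$$\gamma_K=3\log X-\Sigma(K)+O(1)\geq\log X-O(k\log R).$$
On the other hand, \eqref{FinalDisc} shows that for large $k$,
$$\log\log|d_K|\leq\log X-\frac{gk}4\log2+O(k\log R).$$
The implied constants are absolute. So by \eqref{Sizes} we can fix $t$ so large that $\gamma_K\geq\log\log|d_K|+k$ for all large $k$. Since $\log\log|d_K|<\log X=2k\log m$, the theorem follows with $\delta=1/(2\log m)$.
\end{proof}

\end{document}
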